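\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\DIV}{div}
\newcommand{\ee}{\mathrm e}
\newcommand{\rmd}{\mathrm d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\,\mathrm{dvol}}
\newcommand{\gc}{g_{\mathrm c}}
\newcommand{\Mh}{\widehat M}
\newcommand{\Lie}{\mathcal L}
\newcommand{\calW}{\mathcal W}
\newcommand{\calE}{\mathcal E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calH}{\mathcal H}
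\newcommand{\calN}{\mathcal N}
\newcommand{\LB}{\lambda_{\mathrm B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Uniqueness of blow-downs and forward tangent flows\\
for Ricci flows with conical data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Ricci flow for $t\to\infty$ on an asymptotically conical
manifold, and for $t\to0$ at an isolated conical singularity. The initial
metric approaches an arbitrary cone with smooth link at a polynomial rate. We
prove that if the parabolically rescaled flow has bounded geometry along a
single sequence of times, then it converges, without passing to subsequences, to
one expanding gradient soliton. The rate is a power of $|\log t|$, and a power
of $t$ if the soliton is non-degenerate. No sign of the curvature, K\"ahler
structure, stability, or integrability is assumed.

In particular, every Type~III flow on an asymptotically conical manifold of
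non-negative scalar curvature has a unique blow-down. The proof is based on a
\L ojasiewicz--Simon inequality for an entropy that is taken relative to an
approximate similarity profile of infinite mass. \medskip

\noindent\emph{Keywords:} Ricci flow, expanding solitons, uniqueness of tangent
flows, relative entropy, \L ojasiewicz--Simon inequality. \smallskip

\noindent\emph{MSC:} 53E20, 35C06, 35B40.
\end{abstract}

\section{Introduction}
\label{se:intro}

We ask whether a Ricci flow $\partial_tg=-2\Ric(g)$ with conical initial data
selects a unique self-similar profile. The question arises for $t\to\infty$ if
the initial manifold is asymptotic to a cone at infinity, and for $t\to0$ if the
flow resolves a conical singularity. The expected profiles are the
\emph{expanding gradient solitons}, i.e.\ the solutions of
\begin{equation}\label{eq:soliton}
 \Ric(g)+\tfrac12g=\nabla^2f .
\end{equation}
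There is a good theory under positivity conditions on the curvature
\cite{ScS13,Der16,GiS18,CLP24} and for K\"ahler flows \cite{CDS24,Che25,CHL26}.
Where the profile is identified in these works, this rests on the uniqueness or
stability of the soliton belonging to the cone. For a general cone no such
rigidity holds. One cone can carry many solitons \cite{AnK22}, and flows out of
an exact cone need not be self-similar \cite{DOS26}. Thus different sequences of
rescalings might have different limits.

For backward tangent flows, which are shrinking solitons, this possibility has
been excluded in important cases by Simon's method \cite{Sim83}, see
\cite{SuW15} for compact and \cite{LYZ26} for asymptotically conical shrinkers.
The method needs a finite entropy. In the forward direction the natural
candidate is the expander entropy of Feldman, Ilmanen, and Ni \cite{FIN05}, who
point out that it is typically infinite on non-compact solitons. The closest
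work to ours is that of Deruelle and Schulze \cite{DeS21}. They define a
relative entropy for two gradient solitons with the same cone and announce an
extension to Type~III flows out of a cone; see \cite{BeW22} for mean curvature
flow. We know of no earlier uniqueness theorem for blow-downs or forward tangent
flows that applies to general cones.

To describe the result, let $r$ be the radial variable of the cone and let $M_s$
be the compact region enclosed by $\{r=s\}$. Assume that along \emph{one}
sequence of times the regions $M_{b\sqrt t}$, with $b$ fixed, have curvature
$O(1/t)$ and diameter $O(\sqrt t)$. Theorem~\ref{thm:main} provides an
asymptotically conical solution $(g_\infty,f_\infty)$ of \eqref{eq:soliton} and
embeddings $\varphi_t$ such that
\begin{equation}\label{eq:I.rate}
 \big\|t^{-1}\varphi_t^*g(t)-g_\infty\big\|_{C^k(\{r^2\le c|\log t|\})}
 \le C_k\,|\log t|^{-\nu}
\end{equation}
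for \emph{all} large, respectively small, $t$. On the conical part the rescaled
metrics converge even in the original coordinates. The assumption is also
necessary for this conclusion. Under a natural lower bound for the scalar
curvature the diameter bound can be dropped, see Corollary~\ref{co:scalar}.

Our strategy comes from the work of Mielke and Schindler \cite{MiS23} on
reaction-diffusion systems with infinite mass. They pass to parabolic scaling
variables and measure the entropy relative to a profile which has the correct
behavior at infinity but is not a steady state. The scaling itself supplies a
coercive term, so that no logarithmic Sobolev inequality is needed, and the
defect of the profile costs only an exponentially small error. We proceed in two
steps:
\begin{itemize}
\item in the variables $\tau=\log t$ and $r/\sqrt t$ we construct an approximate
profile $(\bar g,F)$, whose density $\ee^F\sim\ee^{r^2/4}$ has infinite mass,
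and a relative entropy $\calE$ with
\begin{equation}\label{eq:I.diss}
 \frac{\rmd}{\rmd\tau}\calE\ \ge\
 \int\big|\Ric+\tfrac12g-\nabla^2f\big|^2\ee^f\dv-C\ee^{-2\sigma|\tau|};
\end{equation}
\item we prove a \L ojasiewicz--Simon inequality near each asymptotically conical
gradient soliton and deduce from \eqref{eq:I.diss} that the rescaled flow has
finite length.
\end{itemize}
Following the geometric convention, our entropy increases. The scaling helps in
both steps. It adds a Boltzmann term to the entropy, which gives a maximum
principle for $f$, and its drift makes the spectrum of the linearized problem
discrete. The error in \eqref{eq:I.diss} comes from replacing the flow by the
profile for $r\gtrsim\sqrt{|\tau|}$. Cut-offs at a growing radius are familiar
from \cite{ChS21}, and renormalized entropies for other types of ends appear in
\cite{DeO20,DKM23}.

Section~\ref{se:closed} recalls the basic identities in the closed case, and
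Section~\ref{se:flow} establishes \eqref{eq:I.diss}. In Section~\ref{se:sub} we
identify subsequential limits; for $t\to\infty$ this requires no Type~III bound.
Section~\ref{se:unique} contains the uniqueness theorem. Two auxiliary proofs
are given in the appendix.

\section{The entropy method on closed manifolds}
\label{se:closed}

For a metric $g$ in dimension $n\ge2$ with scalar curvature $R$ and for a
function $f$ we set
\begin{gather*}
 S(g,f)=\Ric+\tfrac12g-\nabla^2f,\qquad
 V(g,f)=R-2\Delta f-|\nabla f|^2+f+n,\\
 w(g,f)=\big(R+|\nabla f|^2+f+n-1\big)\ee^f\dv_g .
\end{gather*}
We write $\Delta_f=\Delta+\nabla_{\nabla f}$,
$\DIV_fT=\ee^{-f}\DIV(\ee^fT)$, and $\LB(\varrho)=\varrho\log\varrho-\varrho+1\ge0$.
The following identities are versions of those in \cite{Per02,FIN05}.

\begin{lemma}\label{le:identities}
We have $\DIV_fS=\frac12\rmd V$. For a compactly supported variation $(h,\psi)$
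of $(g,f)$ and for $\varrho=\ee^\psi$ we have
\begin{align}
 \int\frac{\rmd}{\rmd s}\Big|_{s=0}w(g{+}sh,f{+}s\psi)
 &=\int\Big({-}\langle S,h\rangle+V\,\big(\psi+\tfrac12\tr h\big)\Big)\ee^f\dv,
 \label{eq:firstvar}\\
 \int\big(w(g,f{+}\psi)-w(g,f)\big)
 &=\int\Big(\frac{|\nabla\varrho|^2}\varrho+\LB(\varrho)+V\,(\varrho{-}1)\Big)
 \ee^f\dv.\label{eq:split}
\end{align}
\end{lemma}
\begin{proof}
For the first claim add $\DIV S=\frac12\rmd R-\rmd\Delta f-\Ric(\nabla f)$ and
$S(\nabla f)=\Ric(\nabla f)+\frac12\rmd(f-|\nabla f|^2)$. For $h=0$,
\eqref{eq:firstvar} is an integration by parts. For $\psi=-\frac12\tr h$ the
measure $\ee^f\dv$ is fixed to first order. Then $R+|\nabla f|^2$ contributes
$-\langle\Ric-\nabla^2f,h\rangle$ by \cite[Sec.\,1.1]{Per02}, and $f$
contributes $-\frac12\tr h$. Linearity gives \eqref{eq:firstvar}. For
\eqref{eq:split} expand the left-hand side and use
$\int\langle\nabla f,\nabla\varrho\rangle\ee^f
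=-\int(\Delta f+|\nabla f|^2)(\varrho-1)\ee^f$.
\end{proof}

The three terms in \eqref{eq:split} are a Fisher information, a relative
Boltzmann entropy, and a mixed term, as in the splitting of \cite{MiS23}. On a
closed manifold, \eqref{eq:split} shows that the solution $f$ of $V=0$ minimizes
$\int w(g,\cdot)$. The scaled Ricci flow $\gamma=g/t$ satisfies
$\partial_\tau\gamma=-2S-2\nabla^2f$, and $\DIV_fS=0$. Hence, by
\eqref{eq:firstvar}, the minimal value grows at the rate $2\int|S|^2\ee^f\dv$.
This is the monotonicity of \cite{FIN05}, written without a constraint on the
mass $\int\ee^f\dv$. In this form it can be adapted to infinite mass.

\section{The Ricci flow with conical data}
\label{se:flow}

We first introduce the scaled flow and its approximate profile. The relative
entropy is then studied in Section~\ref{su:entropy}.

\subsection{The flow and its approximate profile}
\label{su:profile}

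Let $(N,g_N)$ be a closed manifold of dimension $n-1$, not necessarily
connected. On $(0,\infty)\times N$ we have the cone metric
$\gc=\rmd r^2+r^2g_N$ with connection $\nabla_{\rm c}$, the dilations
$\delta_\lambda(r,x)=(\lambda r,x)$, and the field $Z=\frac12r\partial_r$.

Throughout, $(M^n,g(t))$ is a complete connected Ricci flow with bounded
curvature on compact time intervals, so that $R\ge-n/(2t)$. We assume one of the
following, with some $\kappa>0$.
\begin{itemize}
\item[$(\infty)$] The flow is defined for $t\in[0,\infty)$. An open subset of $M$
is identified with $\{r>r_0\}$, the sets $M_s=M\setminus\{r>s\}$ are compact,
and $|\nabla_{\rm c}^k(g(0)-\gc)|\le C_kr^{-\kappa-k}$ for all $k\ge0$.
\item[$(0)$] The flow is defined for $t\in(0,T]$. An open subset of $M$ is
identified with $\{0<r<r_0\}$, and for a compact set $K$ disjoint from it each
$M_s=K\cup\{0<r\le s\}$ is a compact connected domain with boundary $\{r=s\}$.
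For $t\to0$, $g(t)$ converges in $C^\infty_{\rm loc}(\{0<r<r_0\})$ to a metric
$g(0)$ with $|\nabla_{\rm c}^k(g(0)-\gc)|\le C_kr^{\kappa-k}$ for all $k\ge0$.
\end{itemize}
Case $(0)$ includes flows on closed manifolds that start from spaces with
isolated conical singularities. We let $\tau=\log t$ vary in
$I=[\tau_0,\infty)$ or $I=(-\infty,-\tau_0]$, respectively, with $\tau_0$ large.
In both cases we study the limit $|\tau|\to\infty$. Constants may depend on the
flow, but not on $\tau$.

The Ricci flows $g^\tau(s)=\ee^{-\tau}\delta_{\ee^{\tau/2}}^*g(\ee^\tau s)$ satisfy
\begin{equation}\label{eq:initial}
 |\nabla_{\rm c}^k(g^\tau(0)-\gc)|\le C_k\,\ee^{-\kappa|\tau|/3}\,r^{-2-k}
 \quad\text{for }1\le r\le2|\tau| .
\end{equation}
We use pseudolocality in the form of \cite[Thm.\,10.3]{Per02} and \cite{Lu10}: if
initially $|\Rm|\le\rho^{-2}$ on a ball $B(x,\rho)$ of volume at least
$v_0\rho^n$, then $|\Rm|(x,t)\le(\eps\rho)^{-2}$ for $t\le(\eps\rho)^2$, where
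$\eps=\eps(n,v_0)$. We take for $\rho$ a small multiple of $r(x)$; in case $(0)$
we start at a positive time and let it tend to $0$. Shi's local estimates with
initial derivative bounds \cite[Ch.\,3]{MoT07} then give
$|\nabla^k\Rm(g^\tau(s))|\le C_kr^{-2-k}$ on $\{\Lambda\le r\le|\tau|\}$ for
$s\in[0,2]$ and a large constant $\Lambda$. By integration in $s$, the metrics
$g=g^\tau(s)$ satisfy on this set
\begin{equation}\label{eq:AC}
 |\nabla_{\rm c}^k(g-\gc)|\le C_k\,r^{-2-k}\quad\text{for all }k\ge0 .
\end{equation}
Enlarging $\Lambda$ we may assume $\frac12\gc\le g^\tau(s)\le2\gc$.

Let $\Mh=\Omega\cup\{r\ge\Lambda\}$ be obtained by attaching the conical end to a
copy $\Omega$ of $M_s$, which we call the \emph{core}. We extend $r$ smoothly to
the interior of $\Omega$ with values in $[1,\Lambda)$. Integrating the field
$Z$, cut off in the region $r\le\Lambda\ee^{\tau/2}$, we obtain a smooth family
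of embeddings $\Theta_\tau$ of $\{r\le|\tau|\}\subset\Mh$ into $M$ with
$\Theta_\tau=\delta_{\ee^{\tau/2}}$ for $r\ge\Lambda$ and
$\Theta_\tau(\Omega)=M_{\Lambda\ee^{\tau/2}}$. The scaled metric
$\gamma(\tau)=\ee^{-\tau}\Theta_\tau^*g(\ee^\tau)$ solves
\begin{equation}\label{eq:scaled}
 \partial_\tau\gamma=-2\Ric(\gamma)-\gamma+\Lie_X\gamma,
 \qquad\text{where }X=X(\tau)\text{ equals }Z\text{ for }r\ge\Lambda .
\end{equation}

We call a tensor $T$ on the end \emph{negligible}, and write $T\simeq0$, if
\[
 |\nabla_{\rm c}^kT|\le C_{k,a}\,\ee^{-ar^2}
 \quad\text{for all }k\ge0\text{ and all }a<1/4 .
\]
A family is \emph{uniformly negligible} if the constants are the same for all
its members. A product of two negligible tensors is integrable against
$\ee^{r^2/4}$, whereas a single one need not be. To pass from a tensor to its
derivatives we use, on unit balls or boxes, the interpolation inequality
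\begin{equation}\label{eq:interpol}
 \|T\|_{C^k}\le C\,\|T\|_{L^2}^{1-\eps}\,\|T\|_{C^J}^{\eps},
 \qquad \eps\in(0,1),\quad J=J(k,\eps,n).
\end{equation}
The next lemma, proved in the appendix, provides the profile metric.

\begin{lemma}[Approximate profile]\label{le:profile}
Let $L(\tau)=(\kappa|\tau|/10)^{1/2}$. There is a metric $\bar g$ on
$\{r\ge\Lambda\}$ satisfying \eqref{eq:AC} and
\begin{equation}\label{eq:approx}
 \Lie_Z\bar g-2\Ric(\bar g)-\bar g\simeq0,
\end{equation}
such that $\gamma(\tau)-\bar g$ and $\partial_\tau\gamma(\tau)$ are uniformly
negligible on $\{\Lambda\le r\le L(\tau){+}1\}$.
\end{lemma}

The profile density is obtained from $\bar g$ by an explicit formula.

\begin{lemma}\label{le:potential}
Let $\bar g$ satisfy \eqref{eq:AC} and \eqref{eq:approx}. Then
$F=|Z|_{\bar g}^2+R_{\bar g}=r^2/4+O(1)$ satisfies $\nabla F-Z\simeq0$,
$S(\bar g,F)\simeq0$, and $V(\bar g,F)\simeq0$.
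\end{lemma}
\begin{proof}
Let $\alpha=\bar g(Z,\cdot)$ and $\omega=\rmd\alpha$. Since $\gc(Z,\cdot)$ is
closed, $\omega=O(r^{-2})$. Applying $\DIV-\frac12\rmd\tr$ to \eqref{eq:approx}
gives $\Delta\alpha+\Ric(\alpha)\simeq0$, and inserting $Z$ into
\eqref{eq:approx} gives $\Lie_Z\alpha-2\Ric(\alpha)-\alpha\simeq0$. The sum is
$\Delta_H\alpha+\Lie_Z\alpha-\alpha\simeq0$, where
$\Delta_H=-(\rmd\rmd^*+\rmd^*\rmd)$. We apply $\rmd$ and use
$\nabla Z=\frac12\mathrm{Id}+O(r^{-2})$ and $\Rm=O(r^{-2})$. For $a\in(0,1/4)$
this yields, wherever $\omega\ne0$,
\[
 \mathcal A|\omega|\ge-C_a\ee^{-ar^2},\qquad \mathcal A=\Delta+\nabla_Z+Cr^{-2}.
\]
On the other hand,
\begin{equation}\label{eq:barrier}
 \mathcal A\,\ee^{-ar^2}=\big({-}a(1{-}4a)r^2+O(1)\big)\ee^{-ar^2},\qquad
 \mathcal A\,r^{-1}=-\tfrac12r^{-1}+O(r^{-3}).
\end{equation}
Choose $\Lambda_a$ and then $B$ large. For every $\eps>0$, the quotient of
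$|\omega|$ and $B\ee^{-ar^2}+\eps r^{-1}$ is at most $1$ at $r=\Lambda_a$, tends
to $0$ at infinity, and has no interior maximum larger than $1$. Letting
$\eps\to0$ and using \eqref{eq:interpol} we find $\omega\simeq0$.

Now \eqref{eq:approx} gives $\nabla\alpha\simeq\Ric+\frac12\bar g$. The identity
$\nabla^i\nabla_j\alpha_i-\nabla_j\nabla^i\alpha_i=\Ric(\alpha)_j$ implies
$\rmd R\simeq-2\Ric(\alpha)$, and we also have
$\rmd|Z|^2\simeq2\Ric(\alpha)+\alpha$. Hence $\rmd F\simeq\alpha$ and
$S\simeq0$. Finally, $V=2\tr S+F-R-|\nabla F|^2\simeq0$.
\end{proof}

We cut off $F$ in $\{\Lambda\le r\le\Lambda{+}1\}$ and extend it by $F=0$ to
$\Omega$. Let $\chi$ be smooth and decreasing with $\chi=1$ on $(-\infty,0]$ and
$\chi=0$ on $[1,\infty)$. We define complete metrics on $\Mh$ by
\[
 G(\tau)=\gamma(\tau)\ \text{ on }\Omega,\qquad
 G(\tau)=\bar g+\chi\big(r{-}L(\tau)\big)\big(\gamma(\tau)-\bar g\big)
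 \ \text{ for }r\ge\Lambda .
\]
By Lemma~\ref{le:profile}, $G-\bar g$ and $\partial_\tau G$ are uniformly
negligible. Moreover, $R_G\ge-C$ and
\begin{equation}\label{eq:G}
 \partial_\tau G=-2\Ric(G)-G+\Lie_XG+E,\qquad
 |\nabla^kE|\le C_k\,\ee^{-\sigma|\tau|}\,\ee^{-r^2/5}
\end{equation}
for some $\sigma>0$. Indeed, $E$ is uniformly negligible by \eqref{eq:approx},
and it vanishes for $r\le L(\tau)$ by \eqref{eq:scaled}.

\subsection{The relative entropy and its dissipation}
\label{su:entropy}

A smooth pair $p=(g,f)$ on $\Mh$ is \emph{admissible} if it differs from
$\bar p=(\bar g,F)$ by a negligible pair. Then $S(p)$ and $V(p)$ are negligible.
Let $p_\rho$ equal $p$ on $\Omega$ and $\bar p+\chi(r{-}\rho)(p-\bar p)$ on the
end. The \emph{relative entropy} is
\[
 \calW(p)=\lim_{\rho\to\infty}\Big(\int_{\{r\le\rho+1\}}w(p_\rho)
 -\int_{\{\Lambda\le r\le\rho+1\}}w(\bar p)\Big).
\]
To see that the limit exists, apply \eqref{eq:firstvar} along the segment from
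$p_\rho$ to $p_{\rho'}$ for $\rho'>\rho$. The integrand is supported in
$\{r\ge\rho\}$ and bounded by $C\ee^{-2r^2/5+r^2/4}$, because both the variation
and $(S,V)$ are negligible. The same bound and dominated convergence extend
\eqref{eq:firstvar} and \eqref{eq:split} to $\calW$ and to negligible
variations.

\begin{lemma}\label{le:minimizer}
For each $\tau\in I$ there is a unique $f=f(\tau)$ with $V(G(\tau),f)=0$ and
$f-F\to0$ at infinity. It is continuous in $\tau$ with values in
$C^\infty_{\rm loc}$, and $f\le F+C$. There is $\Lambda_1$ such that $f-F$ is
uniformly negligible on $\{r\ge\Lambda_1\}$.
\end{lemma}
\begin{proof}
At a positive maximum of $f_1-f_2$ we have $V(g,f_1)-V(g,f_2)\ge f_1-f_2>0$. This
proves uniqueness, for any metric $g$. For $z=\ee^{(f-F)/2}$ the equation reads
\[
 4\Delta_Fz=(V_0+2\log z)\,z,\qquad V_0=V(G,F).
\]
Here $V_0$ is uniformly negligible on the end and equals $R_G+n$ on $\Omega$. So
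$-C_0\le V_0\le C_1(\tau)$ with positive constants, where $C_1$ is locally
bounded in $\tau$. The constants $\ee^{-C_1/2}$ and $B=\ee^{C_0/2}$ are a sub-
and a supersolution. Between them there is a solution on $\{r\le\rho\}$ with
boundary value $1$.

Let $\zeta=B\ee^{-a(r^2-\Lambda_a^2)}$ with $a\in(0,1/4)$. As in
\eqref{eq:barrier} we have $4\Delta_F\zeta<-B|V_0|$ for $r\ge\Lambda_a$ if
$\Lambda_a$ is large, independently of $\tau$. We also have
$4\Delta_Fz\ge-B|V_0|$ where $z>1$, and $4\Delta_Fz\le|V_0|$ where $z<1$. Since
$|z-1|\le\zeta$ at $r=\Lambda_a$ and at $r=\rho$, the maximum principle gives
$|z-1|\le\zeta$ in between. We let $\rho\to\infty$. Interior elliptic estimates
lose only powers of $r$ and give the bounds for the derivatives. Continuity in
$\tau$ follows from these estimates and uniqueness.
\end{proof}

By \eqref{eq:split}, $f(\tau)$ minimizes $\calW(G(\tau),\cdot)$. From now on we
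write
\[
 S=S(G,f),\quad Y=\nabla f-X,\quad \calE(\tau)=\calW(G,f),\quad
 \calD(\tau)=\int_{\Mh}|S|^2\ee^f\dv_G .
\]
The tensors $S$ and $Y$ are uniformly negligible on $\{r\ge\Lambda_1\}$, and
\eqref{eq:G} becomes
\begin{equation}\label{eq:GY}
 \partial_\tau G=-2S-\Lie_YG+E .
\end{equation}

\begin{proposition}[Entropy-dissipation relation]\label{pr:diss}
The function $\calE$ is of class $C^1$, and
\[
 \calE'=2\calD-\int_{\Mh}\langle S,E\rangle\,\ee^f\dv_G,\qquad
 -C\big(1+\vol_{G}\Omega\big)\le\calE\le C .
\]
\end{proposition}
\begin{proof}
By minimality, $\calE(\tau')-\calE(\tau)$ lies between the values of
$\calW(G(\tau'),\phi)-\calW(G(\tau),\phi)$ for $\phi=f(\tau')$ and for
$\phi=f(\tau)$. With \eqref{eq:firstvar} and the continuity of $f$ we obtain
$\calE'=-\int\langle S,\partial_\tau G\rangle\ee^f\dv$. We insert \eqref{eq:GY}.
The term with $\Lie_YG$ vanishes, since $\DIV_fS=0$ and both $S$ and $Y$ are
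negligible.

For the bounds we apply \eqref{eq:split} at $(G,F)$. Since
$\calW(G,F)=\int_\Omega(R{+}n{-}1)\dv+O(1)$ uniformly in $\tau$, we find
\begin{align*}
 \calW(G,F{+}\log\varrho)=O(1)&+\int_\Omega\Big(\frac{|\nabla\varrho|^2}\varrho
 +\varrho\log\varrho+(R{+}n{-}1)\varrho\Big)\dv\\
 &+\int_{\{r\ge\Lambda\}}\Big(\frac{|\nabla\varrho|^2}\varrho+\LB(\varrho)
 +V_0\,(\varrho{-}1)\Big)\ee^F\dv .
\end{align*}
The first integrand is at least $-C$. For $\varrho=\ee^{f-F}$ the mixed term on
the end is bounded by Lemma~\ref{le:minimizer}, which gives the lower bound. For
the upper bound take $\sqrt\varrho=1-(1{-}\eps)\chi(r{-}\Lambda)$ and let
$\eps\to0$. Then the integral over $\Omega$ tends to $0$, and the other one stays
bounded.
\end{proof}

Young's inequality and \eqref{eq:G} now give \eqref{eq:I.diss}. We absorb the
error by setting $\mathfrak e(\tau)=-\operatorname{sign}(\tau)\,C_*\ee^{-2\sigma|\tau|}$
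with $C_*$ large. Then
\begin{equation}\label{eq:H}
 \calH:=\calE+\mathfrak e\quad\text{satisfies}\quad\calH'\ge d^2,
 \qquad\text{where }d:=\big(\calD+\ee^{-2\sigma|\tau|}\big)^{1/2}.
\end{equation}
Thus $\calH$ has a limit $\calH_\infty$ for $|\tau|\to\infty$. It is always finite
in case $(\infty)$. In case $(0)$ it is finite if
\begin{equation}\label{eq:vol}
 \liminf_{t\to0}\ t^{-n/2}\vol_{g(t)}M_{\Lambda\sqrt t}<\infty .
\end{equation}
In either situation $\int_I\calD\dd\tau<\infty$.

\section{Convergence along subsequences}
\label{se:sub}

We first show that smooth limits which are connected to the conical end are
solitons. The limit may be incomplete, and nothing is assumed about the rest of
the core.

\begin{theorem}[Smooth limits are solitons]\label{thm:sub}
Assume $(\infty)$, or $(0)$ and \eqref{eq:vol}, and let $t_j\to\infty$ or
$t_j\to0$, respectively. Let $M'$ be a connected $n$-manifold and let $\iota_j$
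be embeddings of an exhaustion of $M'$ into $M$ such that
$t_j^{-1}\iota_j^*g(t_js)\to g'(s)$ in $C^\infty_{\rm loc}(M'\times[s_1,s_2])$,
where $0<s_1<s_2$. Assume that
$r(\iota_j(p))/\sqrt{t_j}\to b\in(\Lambda_1\sqrt{s_2},\infty)$ for some $p\in M'$.
Then for each $s\in[s_1,s_2]$ the metric $g'(s)/s$ solves \eqref{eq:soliton} with
some potential.
\end{theorem}
\begin{proof}
Put $\tau_j=\log(t_js)$. As $\calD$ is integrable, we may pass to a subsequence
with $\calD(\tau_j)\to0$ for almost every $s$. Fix such an $s$. A compact subset
of $M'$ corresponds to subsets of $\Mh$ on which $r$ is bounded independently of
$j$. There $G=\gamma$ for large $j$, and $f\le F+C$ is bounded above. Hence the
functions $y_j=\ee^{f(\tau_j)/2}$, transferred to $M'$, are locally bounded,
satisfy $y_j(p)\ge c>0$, and solve
\begin{equation}\label{eq:y}
 4\Delta y=(R+n+2\log y)\,y .
\end{equation}
The right-hand side is locally bounded, so a subsequence converges in
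$C^1_{\rm loc}$ to a solution $y\ge0$ with $y(p)>0$. Locally $\Delta y\le Cy$, so
$y>0$ by the strong maximum principle. The convergence is therefore smooth, and
$\calD(\tau_j)\to0$ gives $S=V=0$ for the pair $(g'(s)/s,\,2\log y)$. The bounds
for $y$ are uniform in $s$, so the same compactness argument covers the remaining
values of $s$.
\end{proof}

By \eqref{eq:AC}, such limits always exist on the end. So the blow-downs of any
flow in case $(\infty)$ are exact gradient solitons there; compare the formal
expansions in \cite{LoW17}. For a stationary $G$ we obtain as a by-product the
answer, for smooth asymptotics, to a question in \cite[Sec.\,1.3]{BaC23}.

\begin{corollary}\label{co:gradient}
Let $2\Ric(g)+g=\Lie_Xg$ on $\Mh$, and assume \eqref{eq:AC} and $X=Z$ on the end.
Then $X$ is a gradient.
\end{corollary}
\begin{proof}
Lemma~\ref{le:potential} and Section~\ref{su:entropy} apply with $G=\bar g=g$ and
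$E=0$. Since $\calE$ is constant, $S=0$, and $Y$ is a negligible Killing field by
\eqref{eq:GY}. From $\nabla^2Y=\Rm*Y$ we see that $q=r^{-2}|Y|^2+|\nabla Y|^2$
satisfies $|\partial_rq|\le Cq/r$. As $q$ decays faster than any power, it
vanishes on the end. Hence $Y=0$.
\end{proof}

\section{Convergence to a unique profile}
\label{se:unique}

We now come to the main result. We write $t_*=\infty$ in case $(\infty)$ and
$t_*=0$ in case $(0)$. A soliton $(g,f)$ is \emph{non-degenerate} if the operator
$\Delta_f+2\Rm$ on symmetric $2$-tensors has no kernel in $L^2(\ee^f\dv)$. Here
$\Rm$ acts as in the Lichnerowicz Laplacian, so that $\Rm(g)=\Ric$.

\begin{theorem}[Uniqueness of the profile]\label{thm:main}
Assume $(\infty)$ or $(0)$. Suppose that there is one sequence $t_j\to t_*$ such
that, for every $b>0$,
\begin{align}
 &\limsup_{j\to\infty}\ t_j\max_{M_{b\sqrt{t_j}}}|\Rm|_{g(t_j)}<\infty,
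 \label{eq:curv}\\
 &\limsup_{j\to\infty}\ t_j^{-1/2}\diam\big(M_{b\sqrt{t_j}},g(t_j)\big)<\infty .
 \label{eq:diam}
\end{align}
Then there are a complete solution $(g_\infty,f_\infty)$ of \eqref{eq:soliton} on
$\Mh$ satisfying \eqref{eq:AC}, constants $c,\nu>0$, and embeddings $\varphi_t$ of
$U_t=\{r^2\le c|\log t|\}\subset\Mh$ into $M$ with the following properties for
$t\to t_*$.
\begin{enumerate}
\item[(a)] For all $k\ge0$ we have
$\|t^{-1}\varphi_t^*g(t)-g_\infty\|_{C^k(U_t,g_\infty)}\le C_k|\log t|^{-\nu}$.
For each $b$, the region $M_{b\sqrt t}$ eventually lies in the image under
$\varphi_t$ of a fixed compact set.
\item[(b)] If the soliton is non-degenerate, $|\log t|^{-\nu}$ can be replaced by
$\ee^{-\nu|\log t|}$.
\item[(c)] The metrics $t^{-1}\delta_{\sqrt t}^*\,g(t)$ converge in
$C^\infty_{\rm loc}(\{r\ge\Lambda\})$.
\end{enumerate}
\end{theorem}

In particular, the bound $|\Rm|\le C/t$ on $M_{b\sqrt t}$ for all $t$ near $t_*$
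is a conclusion. In two natural situations the curvature bound alone suffices.

\begin{corollary}\label{co:scalar}
Theorem~\ref{thm:main} holds without \eqref{eq:diam}
\begin{enumerate}
\item[(i)] in case $(\infty)$, if $g(0)$ has non-negative scalar curvature;
\item[(ii)] in case $(0)$, if the scalar curvature is bounded below on
$M\times(0,T]$ and the vertex carries no volume, i.e.\
$\lim_{s\to0}\liminf_{t\to0}\vol_{g(t)}M_s=0$.
\end{enumerate}
\end{corollary}

Both proofs are given in Section~\ref{su:proof}, after we have studied the
entropy near a soliton.

\subsection{A \L ojasiewicz--Simon inequality}
\label{su:Loj}

Fix an admissible pair $(g_*,f_*)$ with $S=V=0$. Unless indicated otherwise,
operators and norms in this subsection refer to it. Let $Q^m$ be the Hilbert
space of tensors of a given type with
\[
 \|T\|_m^2=\sum_{i+j\le m}\int_{\Mh}r^{2i}\,|\nabla^jT|^2\,\ee^{f_*}\dv<\infty .
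\]
Smooth compactly supported tensors are dense. Both $\nabla$ and multiplication by
$r$ map $Q^{m+1}$ to $Q^m$, and the embedding $Q^{m+1}\subset Q^m$ is compact.
Since $g_*$ has bounded geometry, Sobolev's embedding shows that products are
continuous on $Q^m$ for $m>n$. The following lemma is proved in the appendix.

\begin{lemma}\label{le:iso}
For $\lambda>0$ and $m\ge0$ the operator $\lambda-\Delta_{f_*}:Q^{m+2}\to Q^m$ is
an isomorphism.
\end{lemma}

For a pair $(g,f)$ we also use the quantities
\[
 [T]_m=\max_{j\le m}\ \sup_{\Mh}\ (1+|f|)^{m+n}\,\ee^{f/2}\,|\nabla_g^jT|_g ,
\]
which do not change if $g$, $f$, and $T$ are pulled back by a diffeomorphism. Fix
$k_0=2n+6$ and $\ell=k_0+2$. If $h=g-g_*$ and $f-f_*$ are small in $Q^{k_0}$, then
\begin{equation}\label{eq:compare}
 \|T\|_m\le C[T]_m\ \text{ for }m\le k_0,\qquad
 \|T\|_m\le C(1+\|h\|_m)[T]_m\ \text{ for }m>k_0,
\end{equation}
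where the last constant depends on a bound for $\|h\|_{m-1}$. Indeed,
$\nabla^jT$ is a sum of contractions of
$\nabla_g^{j_0}T\otimes\nabla^{j_1}h\otimes\dots\otimes\nabla^{j_q}h$ with
$j_0+\dots+j_q=j$. The first factor absorbs the weight, and all derivatives of
$h$ except the highest one are bounded pointwise.

\begin{proposition}[\L ojasiewicz--Simon inequality]\label{pr:Loj}
On a neighborhood of $0$ in $Q^\ell$ there are analytic maps
$h\mapsto f_h\in f_*+Q^\ell$ and $h\mapsto\calE_*(h)\in\mathbb R$ with $f_0=f_*$
and $\calE_*(0)=0$, such that $(g,f)=(g_*{+}h,f_h)$ satisfies
\[
 V(g,f)=0,\qquad \mathrm D\calE_*(h)[h']=-\int\langle S(g,f),h'\rangle_g\,\ee^f\dv_g .
\]
Moreover, there is $\theta\in(0,\frac12]$ such that, for all smooth $h$ in this
neighborhood,
\begin{equation}\label{eq:Loj}
 |\calE_*(h)|^{1-\theta}\le C\,[S(g,f)]_{k_0} .
\end{equation}
If $(g_*,f_*)$ is non-degenerate, then
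$|\calE_*(h)|\le C\int|S(g,f)|_g^2\,\ee^f\dv_g$.
\end{proposition}
\begin{proof}
\emph{Step 1: Analyticity.} We describe a pair $(g,f)$ by $u=(h,v)$, where
$g=g_*+h$ and $\ee^f\dv_g=\ee^{v+f_*}\dv_{g_*}$. By \eqref{eq:firstvar} the
$Q^0$-gradient of the entropy is
\[
 \calN(u)=\ee^v\big({-}g_*g^{-1}S\,g^{-1}g_*\,,\ V\big).
\]
As $\calN(0)=0$, this is a finite sum of terms
\[
 A(u)*\nabla^2u,\quad A(u)*\nabla u*\nabla u,\quad rB*A(u)*\nabla u,\quad
 r^2B*A(u)*u,
\]
with convergent power series $A$ and tensors $B$ having bounded derivatives of all
orders. Hence $\calN:Q^{k_0}\to Q^{k_0-2}$ is analytic near $0$, and
\begin{equation}\label{eq:quadratic}
 \|\calN(u)-\mathrm D\calN(0)u\|_0\le C\|u\|_{k_0}\|u\|_2 .
\end{equation}
Put $\calW_*(u)=\int_0^1\langle\calN(su),u\rangle_{Q^0}\dd s$. For smooth compactly
supported $u$ this equals $\int(w(g,f)-w(g_*,f_*))$. By density, $\calN$ is the
gradient of $\calW_*$.

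The derivative of $V(g_*,\cdot)$ at $f_*$ is $1-2\Delta_{f_*}$. So
Lemma~\ref{le:iso} and the implicit function theorem give $f_h$. We let
$\calE_*(h)$ be the value of $\calW_*$ at $(g_*{+}h,f_h)$.

\emph{Step 2: The Hessian.} Let $\beta(u)=\DIV_{f_*}h-\rmd v$, and identify
one-forms with vector fields. At $u=0$ the variation of $f$ is
$\psi=v-\frac12\tr h$. With $\{h,T\}=hT+Th$, the standard variation formulas read
\begin{align*}
 \delta\Ric&=-\tfrac12\Delta h-\Rm(h)+\tfrac12\{h,\Ric\}
 +\tfrac12\Lie_{\DIV h}\,g_*-\tfrac12\nabla^2\tr h,\\
 \delta(\nabla^2f)&=\nabla^2\psi-\tfrac12\Lie_{h(\nabla f_*)}\,g_*
 +\tfrac12\{h,\nabla^2f_*\}+\tfrac12\nabla_{\nabla f_*}h,\\
 \delta V&=-2\Delta_{f_*}v+\DIV_{f_*}\DIV_{f_*}h
 +\langle h,\nabla^2f_*-\Ric\rangle+\psi .
\end{align*}
Inserting \eqref{eq:soliton} we obtain
\[
 \delta S=-\tfrac12\Delta_{f_*}h-\Rm(h)+\tfrac12\Lie_\beta\,g_*,\qquad
 \delta V=v-\Delta_{f_*}v+\DIV_{f_*}\beta .
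\]
The gradient of $\frac12\|\beta(u)\|_0^2$ is
$(-\frac12\Lie_\beta g_*,\DIV_{f_*}\beta)$. Therefore the gradient
$\widetilde\calN$ of $\widetilde\calW=\calW_*-\frac12\|\beta\|_0^2$ satisfies
\[
 \mathrm D\widetilde\calN(0)(h,v)=\big(\tfrac12\Delta_{f_*}h+\Rm(h)\,,\
 v-\Delta_{f_*}v\big).
\]
By Lemma~\ref{le:iso} and the compact embedding, this operator is Fredholm of
index $0$ from $Q^{m+2}$ to $Q^m$ for every $m$.

We use the following abstract result \cite[Thm.\,2]{FeM20}. Let
$\mathcal X\subset\widetilde{\mathcal X}\subset\mathcal X^*$ be continuously
embedded Banach spaces, where the induced bilinear form on $\mathcal X$ is
definite. Let a $C^2$ function $\mathcal F$ near $0\in\mathcal X$ have an analytic
gradient $\mathcal G$ with values in $\widetilde{\mathcal X}$, such that
$\mathcal G(0)=0$ and $\mathrm D\mathcal G(0)$ is Fredholm of index $0$. Then
$|\mathcal F(u)-\mathcal F(0)|^{1-\theta}\le
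C\|\mathcal G(u)\|_{\widetilde{\mathcal X}}$ near $0$ for some
$\theta\in(0,\frac12]$. We apply this to $\widetilde\calW$ with
$\mathcal X=Q^{k_0}$ and $\widetilde{\mathcal X}=Q^{k_0-2}$. Where $\beta$
vanishes, we have $\widetilde\calW=\calW_*$ and $\widetilde\calN=\calN$. Thus
\begin{equation}\label{eq:LojSlice}
 |\calW_*(u)|^{1-\theta}\le C\|\calN(u)\|_{k_0-2}
 \quad\text{for small }u\in Q^{k_0}\text{ with }\beta(u)=0 .
\end{equation}
In the non-degenerate case $\mathrm D\widetilde\calN(0):Q^2\to Q^0$ is invertible.
For the same $u$, \eqref{eq:quadratic} then gives
\begin{equation}\label{eq:LojNondeg}
 |\calW_*(u)|\le C\|u\|_2^2\le C\|\calN(u)\|_0^2 .
\end{equation}

\emph{Step 3: The gauge.} We follow the construction of a slice in \cite{Ebi70}.
For a small vector field $\xi\in Q^{k_0+1}$ the map $\Phi(x)=\exp_x\xi(x)$ is a
diffeomorphism, and the pair $\Phi^*(g,f)$ is described by
\[
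 u^\xi=\big(\Phi^*g_*-g_*\,,\ f_*{\circ}\Phi-f_*+\log\det\mathrm D\Phi\big)+\Phi^*u .
\]
The first summand is a smooth function of $(\xi,r\xi,\nabla\xi)$ that vanishes at
$0$ and has bounded derivatives, uniformly on $\Mh$. So it defines a smooth map
$Q^{k_0+1}\to Q^{k_0}$. Since $r|\xi|$ is bounded, $\Phi$ changes the weights $r$
and $\ee^{f_*}$ only by bounded factors. Hence $\Phi^*$ is uniformly bounded on
$Q^{k_0}$, because in each term of the chain rule all factors but one are bounded
pointwise. Taylor's formula with second-order remainder now shows that
$(u,\xi)\mapsto u^\xi$ is of class $C^1$ from a neighborhood of $0$ in
$Q^{k_0+2}\times Q^{k_0+1}$ to $Q^{k_0}$. We have $\calW_*(u^\xi)=\calW_*(u)$, by a
change of variables if $u$ and $\xi$ have compact support, and by density in
general.

By \eqref{eq:soliton}, the derivative of $\xi\mapsto\beta(u^\xi)$ at $(0,0)$ is
\[
 \xi\ \mapsto\ \DIV_{f_*}(\Lie_\xi g_*)-\rmd\DIV_{f_*}\xi
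 =\Delta_{f_*}\xi+(\Ric-\nabla^2f_*)(\xi)=\Delta_{f_*}\xi-\tfrac12\xi ,
\]
which is an isomorphism $Q^{k_0+1}\to Q^{k_0-1}$. So for each small $u\in Q^\ell$
there is a small $\xi$ with $\beta(u^\xi)=0$. By elliptic regularity, $\xi$ is
smooth if $u$ is.

Now let $u$ describe $(g_*{+}h,f_h)$. Then $V$ also vanishes at $u^\xi$, and
\eqref{eq:compare} together with the invariance of $[\,\cdot\,]_{k_0}$ gives
$\|\calN(u^\xi)\|_{k_0-2}\le C[S(g,f)]_{k_0}$. Likewise,
$\|\calN(u^\xi)\|_0^2\le C\int|S|_g^2\,\ee^f\dv_g$. The assertions follow from
\eqref{eq:LojSlice} and \eqref{eq:LojNondeg}.
\end{proof}

\subsection{Decay estimates and proof of the main result}
\label{su:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: One profile.} We apply the maximum principle to
$(\partial_t-\Delta)|\Rm|^2\le C|\Rm|^3$ on $M_{2\Lambda\sqrt{t_j}}$, where
\eqref{eq:AC} controls the boundary values. By \eqref{eq:curv} there is $c_0>0$
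such that the curvature of $G(\tau)$ is bounded for $\tau-\log t_j\in[0,2c_0]$,
uniformly in $j$. By \eqref{eq:diam}, so is the diameter of $\Omega$. As the end
is non-collapsed, volume comparison bounds the volume of $\Omega$ from above and
the injectivity radius from below. In particular \eqref{eq:vol} holds in case
$(0)$. So $\calH_\infty$ is finite, and we can choose $\tau_j$ with
$\tau_j-\log t_j\in[c_0,2c_0]$ and $\calD(\tau_j)\to0$.

By Shi's estimates and the compactness theorem \cite{Ham95}, a subsequence of
$(\Mh,G(\tau_j))$ converges in the smooth Cheeger--Gromov sense. We may assume that
it also converges on the end in the given coordinates. Then the end embeds into the
limit, and its complement is bounded. In these coordinates the comparison maps tend
to the identity, so we can modify them to equal the identity for $r\ge\Lambda+2$.
This gives diffeomorphisms $\Phi_j$ of $\Mh$, equal to the identity for
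$r\ge\Lambda+2$, with $\Phi_j^*G(\tau_j)\to g_*$ in $C^\infty_{\rm loc}$. As in the
proof of Theorem~\ref{thm:sub} we may assume $f(\tau_j)\circ\Phi_j\to f_*$, and
$S=V=0$ at $(g_*,f_*)$. By uniform negligibility, $(g_*,f_*)$ is admissible and
$\Phi_j^*G(\tau_j)-g_*\to0$ in every $Q^m$.

We apply Section~\ref{su:Loj} to $(g_*,f_*)$. Fix $\eta>0$ so small that
\eqref{eq:compare} and Proposition~\ref{pr:Loj} apply for $\|h\|_\ell\le\eta$, and
fix $\eps>0$ so small that
\[
 \vartheta:=1-(1{-}\theta)\,\frac{1+\eps}{1-\eps}>0 .
\]

\emph{Step 2: Removing the transport term.} Let $\Psi_\tau$ solve
$\partial_\tau\Psi_\tau=Y(\tau)\circ\Psi_\tau$ with $\Psi_{\tau_j}=\Phi_j$, and put
$h_j(\tau)=\Psi_\tau^*G(\tau)-g_*$. On compact time intervals the displacement of
$\Psi_\tau$ is uniformly negligible. Hence $h_j$ is a $C^1$ curve in every $Q^m$,
and \eqref{eq:GY} gives
\begin{equation}\label{eq:h}
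 \partial_\tau h_j=\Psi_\tau^*(-2S+E).
\end{equation}
As long as $\|h_j\|_\ell\le\eta$, the uniqueness argument of
Lemma~\ref{le:minimizer} shows $f\circ\Psi_\tau=f_{h_j}$. Comparing
Propositions~\ref{pr:diss} and~\ref{pr:Loj} we see that
$m_j:=\calE_*(h_j)+\mathfrak e$ satisfies
\begin{equation}\label{eq:m}
 m_j'=\calH'\ge d^2,\qquad\text{and}\qquad m_j(\tau_j)\to0\ \text{ for }j\to\infty .
\end{equation}

\emph{Step 3: Estimates near the profile.} Assume $\|h_j\|_\ell\le\eta$ on an
interval $[\tau_j,\tau']\subset I$. The following constants depend neither on $j$
nor on $\tau'$. On this interval $G$ has bounded curvature, and both its
injectivity radius and $f$ are bounded below, since this is true for
$(g_*{+}h_j,f_{h_j})$. By Step~1 the curvature is also bounded on
$[\tau_j{-}c_0,\tau_j]$. On $\{r\le L\}$ the metric $G$ is the rescaled Ricci flow,
so Shi's estimates bound all derivatives of the curvature on
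$\{r\le\Lambda_1{+}2\}$. Then \eqref{eq:y} and $f\le F+C$ bound all derivatives of
$f$ on $\{r\le\Lambda_1{+}1\}$. Together with Lemma~\ref{le:minimizer} we obtain,
on all of $\Mh$,
\[
 |f-r^2/4|\le C,\qquad|\nabla f|\le Cr,\qquad
 |\nabla^iS|\le C_i\,\ee^{-3f/4}\ \text{ for all }i .
\]
On unit balls, \eqref{eq:interpol} now yields
$|\nabla^iS|\le C_i\,\calD^{(1-\eps)/2}\exp\big({-}(\frac12{+}\frac\eps4)f+Cr\big)$.
With \eqref{eq:G} it follows that
\begin{equation}\label{eq:Sbound}
 [S]_m+[E]_m\le C_m\,d^{1-\eps}\quad\text{for all }m .
\end{equation}
By \eqref{eq:compare}, \eqref{eq:h}, \eqref{eq:Loj}, and
$|\mathfrak e|^{1-\theta}\le C\ee^{-\sigma|\tau|}$ we conclude
\begin{equation}\label{eq:two}
 \|\partial_\tau h_j\|_\ell\le Cd^{1-\eps},\qquad|m_j|^{1-\theta}\le Cd^{1-\eps}.
\end{equation}
Hence $m_j'\ge d^{1-\eps}d^{1+\eps}\ge c\,d^{1-\eps}|m_j|^{1-\vartheta}$. Since
$m_j$ is strictly increasing, it vanishes at most once, and integration gives
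\begin{equation}\label{eq:length}
 \int_{\tau_j}^{\tau'}d^{1-\eps}\dd\tau
 \le C\big(|m_j(\tau_j)|^\vartheta+|m_j(\tau')|^\vartheta\big).
\end{equation}

\emph{Step 4: The flow stays near the profile.} Since $\calH_\infty$ is finite, we
can make the oscillation of $\calH$ as small as we wish by replacing $I$ with a
smaller half-line. This does not change the constants. By \eqref{eq:m}, the
right-hand side of \eqref{eq:length} is then small for all large $j$, and
\eqref{eq:two} gives $\|h_j(\tau')\|_\ell\le\eta/2$. By continuity, Step~3 applies on
all of $I\cap[\tau_j,\infty)$.

In case $(\infty)$ we fix a large $j$. Then $d^{1-\eps}$ is integrable, so
$\liminf d=0$, and \eqref{eq:two} forces the monotone function $m_j$ to tend to
$0$. Thus $m_j=\calH-\calH_\infty$.

In case $(0)$ we first let $j\to\infty$. It follows that the bounds of Step~3 for
$G$, $f$, and $S$ hold on all of $I$, and that $\int_Id^{1-\eps}\dd\tau$ is small.
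Moreover, $m_j(\tau)\to\calH(\tau)-\calH_\infty$ for each $\tau$ by \eqref{eq:m}. Now
we fix a large $j$. By \eqref{eq:Sbound}, the first estimate in \eqref{eq:two} also
holds for $\tau<\tau_j$ as long as $\|h_j\|_\ell\le\eta$, and therefore for all such
$\tau$.

In both cases we have found one curve $h=h_j$ such that, for all large $|\tau|$, we
have $\|h\|_\ell\le\eta$, \eqref{eq:Sbound}, and
\begin{equation}\label{eq:LojH}
 |\calH-\calH_\infty|^{1-\theta}\le Cd^{1-\eps}.
\end{equation}

\emph{Step 5: The rates.} By \eqref{eq:H} and \eqref{eq:LojH} we have
$\calH'\ge c|\calH-\calH_\infty|^q$ with $q=2(1{-}\theta)/(1{-}\eps)>1$. Hence
$|\calH-\calH_\infty|\le C|\tau|^{-1/(q-1)}$, and as in \eqref{eq:length} we get
\begin{equation}\label{eq:tail}
 \int_{\{s\in I:\,|s|\ge|\tau|\}}d^{1-\eps}\dd s
 \le C|\calH(\tau)-\calH_\infty|^\vartheta\le C|\tau|^{-\nu},
 \qquad\nu=\frac\vartheta{q-1}.
\end{equation}
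By \eqref{eq:compare}, \eqref{eq:h}, \eqref{eq:Sbound}, Gr\"onwall's lemma, and
induction on $m$, the curve $h$ is bounded in every $Q^m$. It therefore has a limit
$h_\infty$ with $\|h(\tau)-h_\infty\|_m\le C_m|\tau|^{-\nu}$. The metric
$g_\infty=g_*+h_\infty$ satisfies \eqref{eq:AC}. With $f_\infty=f_{h_\infty}$ it
solves \eqref{eq:soliton}, because $\liminf\calD=0$.

Both $f$ and $f\circ\Psi_\tau$ equal $r^2/4+O(1)$, so $|r^2\circ\Psi_\tau-r^2|\le C$.
For $c<\kappa/10$ and large $|\tau|$, the set $\Psi_\tau(U_t)$ thus lies in
$\{r\le L\}$, where $G=\gamma$. This proves (a) with
$\varphi_t=\Theta_\tau\circ\Psi_\tau$.

Since the potentials are proper, a subsequence of the maps
$\Psi_{\tau_i}^{-1}\circ\Phi_i$ converges for $i\to\infty$ to an isometry between
$(g_*,f_*)$ and $(g_\infty,f_\infty)$. If this soliton is non-degenerate, the last
part of Proposition~\ref{pr:Loj} improves \eqref{eq:LojH} to
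$|\calH-\calH_\infty|\le Cd^2\le C\calH'$. Then $\calH-\calH_\infty$ decays
exponentially in $|\tau|$, and (b) follows from the first inequality in
\eqref{eq:tail}.

\emph{Step 6: The original coordinates.} Let $W(\tau)$ be the gradient of $f_h$
with respect to $g_*+h$. Then
$\|\partial_\tau W\|_{\ell-1}\le C\|\partial_\tau h\|_\ell$. By Sobolev's embedding,
$B=(\Psi_\tau)_*\partial_\tau W$ satisfies $|B|+|\nabla B|\le Cd^{1-\eps}/r$. We
differentiate $\nabla f=(\Psi_\tau)_*W$. On the end, where $\nabla f=Y+Z$, this gives
\[
 \partial_\tau Y=-\Lie_Y(Y+Z)+B=\Lie_ZY+B .
\]
For $\tau'<\tau$ it follows that
\[
 Y(\tau)=\delta^*_{\ee^{(\tau-\tau')/2}}Y(\tau')
 +\int_{\tau'}^\tau\delta^*_{\ee^{(\tau-s)/2}}B(s)\dd s .
\]
If a vector field and its first derivative are $O(1/r)$, then its pull-back by
$\delta_\lambda$ is $O(1/\lambda)$ in $C^1(\{r\ge\Lambda\})$ for $\lambda\ge1$. Hence
\[
 \|Y(\tau)\|_{C^1(\{r\ge\Lambda\})}\le C\ee^{-(\tau-\tau')/2}
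 +C\int_{\tau'}^\tau\ee^{-(\tau-s)/2}\,d(s)^{1-\eps}\dd s .
\]
We keep $\tau'$ fixed in case $(\infty)$ and let $\tau'\to-\infty$ in case $(0)$.
The right-hand side is then integrable in $\tau$. By \eqref{eq:GY} and
\eqref{eq:Sbound}, so is $\sup_{r\ge\Lambda}|\partial_\tau G|$. Thus $G(\tau)$
converges uniformly on the end, and \eqref{eq:AC} gives (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:scalar}]
In case (ii) we have $\vol_{g(t)}M_s\le\ee^{Ct}\vol_{g(t')}M_s$ for $t'<t$. Letting
$t'\to0$ and using that the vertex carries no volume, we obtain
$\vol_{g(t)}M_s\le Cs^n$, hence \eqref{eq:vol}. So Theorem~\ref{thm:sub} is
available in both cases, and all rescaled limits have $R\ge0$.

Suppose that \eqref{eq:diam} fails. By \eqref{eq:AC}, the diameter of $\Omega$ for
$G(\log t_j)$ is then unbounded. The core is connected, and its boundary has
finitely many components of bounded diameter. So for any given $\rho>0$ there are,
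along a subsequence, points $x_j\in\Omega$ at distance exactly $\rho$ from
$\partial\Omega$. As in Step~1 above, the curvature stays bounded for a short time.
We choose base points in the end next to $x_j$ and apply \cite{Ham95} and the proof
of Theorem~\ref{thm:sub}. This gives a complete limit with $S=V=0$, $R\ge0$, and
$|\Rm|\le C$, which contains a ball $B(x,\rho')$ with $\rho'=c\rho$ on which
$f\le C_0$. The positive constants $c$, $C$, and $C_0$ do not depend on $\rho$.

From $S=V=0$ we get $f=|\nabla f|^2+R\ge0$ and $\Delta f=R+n/2\ge n/2$. Hence
$f-2C_0\dist(x,\cdot)^2/\rho'^2$ has an interior maximum in the ball. At this point
the Laplacian comparison theorem, in the barrier sense, gives
$n/2\le C(1+\rho')/\rho'^2$. This is false for large $\rho$.
\end{proof}

Two questions are left open. If the curvature of the core is unbounded along every
sequence, Theorem~\ref{thm:sub} still describes the smooth part of each blow-down
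that is connected to the end, but we do not know whether this part is unique.
Moreover, the polynomial rate $\kappa>0$ is used to make the error in \eqref{eq:G}
exponentially small, and we have not determined the weakest rate for which
Theorem~\ref{thm:main} holds.

\appendix
\section{Appendices}

It remains to prove Lemmas~\ref{le:profile} and~\ref{le:iso}.

\begin{proof}[Proof of Lemma~\ref{le:profile}]
Let $\tau,\tau'\in I$ with $|\tau'|\ge|\tau|$. We compare the Ricci flows
$g=g^\tau$ and $g'=g^{\tau'}$ on $\{\Lambda\le r\le|\tau|\}\times[0,1]$ by
Kotschwar's energy method \cite{Kot14}. Let $P=\Rm-\Rm'$ be the difference of the
$(3,1)$ curvature tensors, $A=(g-g',\nabla-\nabla')$, and
$U^a=g^{ab}\nabla_b\Rm'-g'^{ab}\nabla'_b\Rm'$. Subtracting the evolution equations
and using \eqref{eq:AC} gives
\[
 |\partial_sP-\Delta P-\DIV U|+|U|\le C(|P|+|A|),\qquad
 |\partial_sA|\le C(|P|+|\nabla P|+|A|),
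\]
and all these tensors are bounded.

Given a small $\eps>0$, choose $\Lambda_\eps\ge\Lambda$ such that
$|\nabla r|_g\le1+\eps$ for $r\ge\Lambda_\eps$. For
$\Lambda_\eps+1\le\rho\le2L(\tau)$ put
\[
 \psi=\tfrac\rho2\big(\rho-\Lambda_\eps-|r-\rho|\big),\qquad
 J(s)=\int_{\{\psi\ge0\}}\big(|P|^2+|A|^2\big)\ee^{2\psi}\dv_{g(s)} .
\]
We integrate by parts. The weight equals $1$ on the boundary, so the boundary terms
are $O(\rho^{n-1})$. With $|\nabla\psi|\le(1{+}\eps)\rho/2$ and Young's inequality we
find
\begin{align*}
 J'&\le\int\Big({-}2|\nabla P|^2+4|\nabla\psi||P||\nabla P|
 +C(|P|{+}|A|)|\nabla P|\Big)\ee^{2\psi}\dv+C\rho J+C\rho^{n-1}\\
 &\le\big((1{+}C\eps)\rho^2/2+C_\eps\big)J+C\rho^{n-1}.
\end{align*}
By \eqref{eq:initial} and $\rho^2\le2\kappa|\tau|/5$ we have
$J(0)\le C\rho^n\ee^{\rho^2-2\kappa|\tau|/3}\le C\rho^n$. Hence
$J(1)\le C_\eps\rho^n\ee^{(1+C\eps)\rho^2/2}$. For $|r-\rho|\le1$ the weight is at
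least $\ee^{\rho^2-C_\eps\rho}$, and we conclude that
\[
 \|\gamma(\tau)-\gamma(\tau')\|_{L^2(\{|r-\rho|\le1\})}\le C_a\ee^{-a\rho^2}
 \quad\text{for all }a<1/4\text{ and }\Lambda+1\le\rho\le2L(\tau).
\]
For $\rho\le\Lambda_\eps+1$ this holds simply by enlarging $C_a$.

By \eqref{eq:AC}, $\gamma(\tau'_i)$ converges in $C^\infty_{\rm loc}$ to a metric
$\bar g$ satisfying \eqref{eq:AC} along some sequence $|\tau_i'|\to\infty$. The last
estimate then holds for $\gamma(\tau)-\bar g$. The equation
$\partial_\tau\gamma=-2\Ric(\gamma)+(\Lie_Z-1)(\gamma-\gc)$ and \eqref{eq:AC} show
that all derivatives of $\gamma$ in space and in $\tau$ are bounded. So
\eqref{eq:interpol} on unit space-time boxes proves that $\gamma-\bar g$ and
$\partial_\tau\gamma$ are uniformly negligible for $r\le L+1$. Passing to the limit
along $\tau_i'$ in \eqref{eq:scaled} gives \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:iso}]
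The operator is bounded, and it is injective by integration by parts. For
$T'\in Q^m$ the Lax--Milgram lemma gives a weak solution $T\in H^1(\ee^{f_*}\dv)$ of
$(\lambda-\Delta_{f_*})T=T'$. Multiplication by $\ee^{f_*/2}$ identifies $Q^m$ with
the space of tensors $y$ such that $r^i\nabla^jy\in L^2$ for $i+j\le m$. For
$y=\ee^{f_*/2}T$ and $z=\ee^{f_*/2}T'$ we have
\[
 (\lambda-\Delta+q)\,y=z,\qquad
 q=\tfrac14|\nabla f_*|^2+\tfrac12\Delta f_*=\tfrac1{16}r^2+O(1).
\]
Testing with $\zeta^2y$ for a compactly supported function $\zeta$ gives
\[
 \int(\lambda+q)\zeta^2|y|^2\dv\le\int\big(|\nabla\zeta|^2|y|^2+\zeta^2|y||z|\big)\dv .
\]
We take $\zeta=r^{i+1}\chi(r/\rho-1)$ and let $\rho\to\infty$. Successively for
$i=-1,\dots,m$ this yields
$\|r^{i+2}y\|_{L^2}\le C(\|r^{i+1}y\|_{L^2}+\|r^iz\|_{L^2})$. On a ball $B$ of radius
comparable to $1/r$ the rescaled equation has uniformly smooth coefficients, so
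interior estimates give
\[
 \sum_{j\le m+2}\|r^{m+2-j}\nabla^jy\|_{L^2(B)}
 \le C\sum_{j\le m}\|r^{m-j}\nabla^jz\|_{L^2(2B)}+C\|r^{m+2}y\|_{L^2(2B)} .
\]
Summing the squares over a cover with bounded overlap shows $T\in Q^{m+2}$.
\end{proof}

\end{document}
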